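\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\A{{\mathbf A}}
\def\bD{{\mathbf D}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\gr{\mathrm{Gr}}
\def\al{\widetilde{\alpha}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title[Bernstein-Sato polynomials in bounded degree]{Bernstein-Sato polynomials and minimal exponents in bounded degree}
\author{Claude}
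\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the roots of the Bernstein-Sato polynomials of all complex polynomials of degree at most $d$, in any number of variables, form a closed discrete subset of $\R$, and that each root occurs with bounded multiplicity. In particular, the minimal exponents of local complete intersections defined in degree at most $d$ form a discrete set. We also prove analogues of Stillman's conjecture for Hodge ideals and for the Hodge filtration on local cohomology, and we show that $k$-rationality can be tested on linear sections of bounded dimension. The main step is a new characterization of higher Du Bois singularities: for $k\geq 1$, a flat morphism of smooth varieties has $k$-Du Bois fibers if and only if pull-back commutes with all $V$-filtrations in the first $k+1$ steps of the Hodge filtration.
\end{abstract}

\maketitle

\section{Introduction}

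Many invariants of singularities are governed by the Bernstein-Sato polynomial. Recall that for a nonconstant $f\in\C[x_1,\ldots,x_n]$, this is the monic polynomial $b_f(s)$ of least degree such that
$$b_f(s)f^s\in\cD_{\A^n}[s]\cdot f^{s+1}.$$
Its roots are negative rational numbers, by a theorem of Kashiwara. Up to sign, they include the log canonical threshold of $f$, the jumping numbers in $(0,1]$, and the minimal exponent. The minimal exponent $\al(Z)$ is also defined for a local complete intersection $Z$ of codimension $r$ in a smooth variety \cite{CDMO}, and it locates $Z$ in the hierarchy of higher singularities. Namely, $Z$ is $k$-Du Bois precisely when $\al(Z)\geq k+r$, by \cite{MP2} and \cite{CDMO}, and $k$-rational precisely when $\al(Z)>k+r$, by the main result of Chen, Dirks, and Musta\c{t}\u{a} in \cite{CDM}.

The classical finiteness theorems for these invariants require the dimension to be fixed. This is so for the ascending chain condition for log canonical thresholds \cite{dFEM}. It is also so for Lyubeznik's theorem \cite{Ly}, refined by Leykin \cite{Le}, that only finitely many $b_f(s)$ occur when both $n$ and $\deg(f)$ are bounded. The purpose of this paper is to remove the dependence on $n$.

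Already for quadrics there are infinitely many Bernstein-Sato polynomials, since $x_1^2+\ldots+x_n^2$ has the root $-n/2$. These roots tend to $-\infty$, and we show that this is the only way in which finiteness fails. Given $b(s)=\prod_{\alpha}(s+\alpha)^{m_{\alpha}}$, with all $\alpha$ real, we put
$$b^{\leq C}(s)=\prod_{\alpha\leq C}(s+\alpha)^{m_{\alpha}}.$$

\begin{thm}\label{thm_main}
Let $d$ and $C$ be positive integers. When $f$ runs over all nonconstant complex polynomials of degree at most $d$, in any number of variables, only finitely many polynomials $b_f^{\leq C}(s)$ occur.
\end{thm}

Thus the denominator and the multiplicity of a root of $b_f(s)$ are bounded in terms of $\deg(f)$ and the size of the root. We obtain similar statements in higher codimension, with no bound on the number of equations. Below, $b_{\fa}(s)$ denotes the Bernstein-Sato polynomial of an ideal, in the sense of \cite{BMS}.

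\begin{cor}\label{cor_main}
Let $d$ and $C$ be positive integers, and let $n$ be arbitrary. Each of the following sets is finite:
\begin{enumerate}
\item[(i)] The set of polynomials $b_{\fa}^{\leq C}(s)$, where $\fa\subseteq\C[x_1,\ldots,x_n]$ is a nonzero proper ideal generated in degree at most $d$.
\item[(ii)] The set of minimal exponents $\al_x(Z)\leq C$, where $Z\subseteq\A^n$ is a local complete intersection defined by equations of degree at most $d$, and $x\in Z$.
\item[(iii)] The set of poles with real part at least $-C$ of the distributions $|f|^s$ on $\R^n$, where $f$ is a nonconstant real polynomial of degree at most $d$.
\end{enumerate}
\end{cor}

The model for these results is Stillman's conjecture, proved by Ananyan and Hochster \cite{AH}. It says that the projective dimension of an ideal generated by $r$ forms of degree at most $d$ is bounded independently of $n$. Their proof places the given forms in a polynomial subring with a bounded number of generators, over which the ambient ring is flat. Erman, Sam, and Snowden \cite{ESS}, using a theorem of Draisma \cite{Dr}, extended the bound to a large class of semicontinuous invariants. Neither method applies directly to $b_f(s)$, which is neither semicontinuous in families nor preserved by flat pull-back. We show that the subring can nevertheless be chosen to control any prescribed number of steps of the Hodge filtration. In the next statement, $I_p(\alpha D)$ is the $p$-th Hodge ideal of the $\Q$-divisor $\alpha D$.

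\begin{thm}\label{thm_Stillman}
For all positive integers $d$, $r$, and $k$, there is an integer $E$ with the following property. Any $r$ elements of degree at most $d$ in $R=\C[x_1,\ldots,x_n]$ lie in a polynomial subring $S$ in at most $E$ variables, over which $R$ is faithfully flat, such that for all $p\leq k$:
\begin{enumerate}
\item[(i)] If $D$ is a reduced divisor in $\A^n$ defined by an element of $S$ and $\alpha\in\Q_{>0}$, then $I_p(\alpha D)$ is generated by elements of $S$.
\item[(ii)] For every ideal $\fa\subseteq S$ and every $q$, we have $F_pH^q_{\fa R}(R)=R\otimes_SF_pH^q_{\fa}(S)$.
\end{enumerate}
In particular, all these $R$-modules have projective dimension at most $E$.
\end{thm}

We next turn to the detection of higher rational and higher Du Bois singularities.

\begin{thm}\label{thm_sections}
For all positive integers $d$, $r$, and $C$, there is an integer $\ell$ with the following property. Let $Z\subseteq\A^n$, with $n\geq\ell$, be a local complete intersection of pure codimension $r$, defined by equations of degree at most $d$.
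\begin{enumerate}
\item[(i)] If $x\in Z$ and $L$ is a general $\ell$-dimensional affine subspace through $x$, then
$$\min\big\{\al_x(Z\cap L),C\big\}=\min\big\{\al_x(Z),C\big\},$$
where the first minimal exponent is computed in $L$.
\item[(ii)] For every $c<C$, each irreducible component of $\{x\in Z\mid\al_x(Z)\leq c\}$ has codimension at most $\ell$ in $\A^n$.
\end{enumerate}
\end{thm}

Taking $C=k+r+1$, we see that $Z$ is $k$-rational, or $k$-Du Bois, at $x$ if and only if $Z\cap L$ is. Moreover, if either property holds in codimension $\ell$, then it holds everywhere.

All of the above rests on a result with no degree hypothesis. For a nonzero regular function $f$ on a smooth irreducible variety $X$, let $B_f=\bigoplus_{j\geq 0}\cO_X\partial_t^j\delta_f$ be the push-forward of $\cO_X$ by the graph embedding. We write $F_pV^{\beta}B_f$ for the intersection of $\bigoplus_{j\leq p}\cO_X\partial_t^j\delta_f$ with the term $V^{\beta}B_f$ of the Kashiwara-Malgrange filtration.

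\begin{thm}\label{thm_pullback}
Let $g\colon X\to Y$ be a flat morphism of smooth, irreducible complex varieties, and let $k\geq 1$. The following are equivalent:
\begin{enumerate}
\item[(a)] The fibers of $g$ are reduced and have $k$-Du Bois singularities.
\item[(b)] For every nonzero regular function $P$ on an open subset of $Y$, we have
$$F_pV^{\beta}B_{P\circ g}=g^*\big(F_pV^{\beta}B_P\big)\quad\text{for all}\quad p\leq k,\ \beta\in\Q.$$
\end{enumerate}
\end{thm}

Compatibility of the $V$-filtration with pull-back is standard for smooth morphisms, and it is known for transversal restrictions by \cite{DMST}. In Theorem~\ref{thm_pullback} there is no transversality assumption: $P$ may be arbitrarily singular along the critical values of $g$. The proof uses Saito's theory of mixed Hodge modules, the description of $k$-rationality via the intersection complex in \cite{CDM}, and Chen's inversion of adjunction \cite{Ch}.

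We note that our arguments do not give explicit values for $E$ and $\ell$, nor explicit descriptions of the finite sets in Theorem~\ref{thm_main} and Corollary~\ref{cor_main}.

\medskip

\noindent{\bf Outline of the paper}. Section~\ref{sec_background} collects the results that we use from the literature. Theorem~\ref{thm_pullback} is proved in Section~\ref{sec_pullback}, along with its consequences for Hodge ideals, minimal exponents, and Bernstein-Sato polynomials. In Section~\ref{sec_small} we construct the small subalgebras to which it is applied. The remaining statements are deduced in Section~\ref{sec_uniform}.

\section{Background material}\label{sec_background}

All varieties are defined over $\C$, and fibers are taken over closed points unless we say otherwise.

\subsection{$V$-filtrations and Bernstein-Sato polynomials}\label{sec_V}
Let $f$ be a nonzero regular function on a smooth, irreducible variety $X$. We refer to \cite[Section~2]{MP1} for the following facts. Put $s=-\partial_tt$. We may view $B_f$ as a submodule of $\cO_X[1/f,s]f^s$, with $\delta_f=f^s$ and with $t$ acting by $s\mapsto s+1$. In particular, $t$ is injective on $B_f$. We put
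$$F_pB_f=\bigoplus_{0\leq j\leq p}\cO_X\partial_t^j\delta_f.$$
This is the Hodge filtration, with the index shifted by $1$ from the convention in \cite{CDM}. We have $sF_p\subseteq F_{p+1}$. Moreover, $tu\in F_p$ if and only if $u\in F_p$, since $t$ multiplies the top coefficient by $f$.

The filtration $(V^{\beta}B_f)_{\beta\in\Q}$ is decreasing and discrete, and $s+\beta$ is nilpotent on $\gr_V^{\beta}B_f$. We have $\delta_f\in V^{>0}$, $\partial_tV^{\beta}\subseteq V^{\beta-1}$, and $tV^{\beta}\subseteq V^{\beta+1}$, the last inclusion being an equality for $\beta>0$. We give $\gr_V^{\beta}B_f$ the induced filtration.

\begin{lem}\label{lem_shift}
For every $\beta\in\Q$, there is $\gamma\in(0,1]$ such that, for all $p$, the $\cO_X$-module $F_p\gr_V^{\beta}B_f$ embeds in $F_p\gr_V^{\gamma}B_f$.
\end{lem}

\begin{proof}
For $\beta>0$, the properties above show that $t\colon F_p\gr_V^{\beta}\to F_p\gr_V^{\beta+1}$ is bijective. It is thus enough to show that this map is injective for $\beta\leq 0$. If $\beta<0$, this holds because $\partial_tt$ is invertible on $\gr_V^{\beta}$. If $u\in V^0$ and $tu\in V^{>1}=tV^{>0}$, then $u\in V^{>0}$, which settles the case $\beta=0$.
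\end{proof}

We will also use Sabbah's description of the $V$-filtration. For a section $u$ of $B_f$, the polynomials $b$ such that $b(s)u\in\cD_X\langle s,t\rangle\cdot tu$ form a nonzero ideal. If $b_u$ is its monic generator, then $b_{\delta_f}=b_f$ and
\begin{equation}\label{eq_Sabbah}
u\in V^{\beta}B_f\quad\text{if and only if all roots of $b_u$ are}\ \leq-\beta.
\end{equation}

Suppose that $f$ defines a reduced divisor $D$ and $\alpha\in\Q_{>0}$. By \cite[Theorem~A]{MP1}, the Hodge ideal $I_p(\alpha D)$ is the image of the $\cO_X$-linear map
\begin{equation}\label{eq_Hodge_ideal}
F_pV^{\alpha}B_f\to\cO_X,\qquad\sum_{j=0}^pv_j\partial_t^j\delta_f\mapsto\sum_{j=0}^p\alpha(\alpha+1)\cdots(\alpha+j-1)f^{p-j}v_j.
\end{equation}
The Hodge filtration on $\cO_X[1/f]$ is given by $F_p\cO_X[1/f]=I_p(D)f^{-p-1}$.

\subsection{Mixed Hodge modules}
Our references are \cite{Sa1} and \cite{Sa2}, and we use left $\cD$-modules. If $M$ is a mixed Hodge module on a smooth $N$-dimensional variety, with underlying filtered $\cD$-module $(\cM,F)$, we put
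$$h(M)=N-\min\{p\mid F_p\cM\neq 0\},\qquad h(0)=-\infty.$$
This is the negative of the first index of the Hodge filtration on the corresponding right $\cD$-module. It is unchanged by closed embeddings, so it also makes sense on singular varieties. For example, if $X$ is smooth of dimension $n$, then $h(\Q_X^H[n])=n$. For a bounded complex $M$, we put $h(M)=\max_ih(\cH^iM)$.

If $a\colon T\hookrightarrow X$ is a closed embedding, we write $\cH^i_T(M)$ for $\cH^i(a_*a^!M)$. On a smooth variety, its underlying $\cD$-module is the usual local cohomology sheaf. The next lemma is well known. Estimates of this kind are used, for instance, in \cite{KS} and \cite{Pa}.

\begin{lem}\label{lem_h}
The invariant $h$ has the following properties:
\begin{enumerate}
\item[(i)] $h(M)$ is the maximum of $h$ over the simple subquotients of the $\cH^iM$.
\item[(ii)] $h\big(M(-1)\big)=h(M)+1$.
\item[(iii)] $h(\pi_*M)\leq h(M)$ for every projective morphism $\pi$.
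\item[(iv)] $h\big(\cH^i_T(M)\big)\leq h(M)$ for every closed subset $T$ and every $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) follows from the strictness of morphisms, and (ii) from the definition of the Tate twist. By (i) and long exact sequences, it suffices to prove (iii) and (iv) when $M$ is a single module. We use right $\cD$-modules for the rest of this proof.

For (iii), factor $\pi$ as a closed embedding followed by a projection. Then $F_p\cH^i(\pi_*M)$ is computed from a relative Spencer complex that involves only the $F_j\cM$ with $j\leq p$.

For (iv), we may work locally, and by induction on the number of equations we may assume that $T$ is the zero locus of one function $f$. By \cite[Corollary~2.24]{Sa2}, the object $a_*a^!M$ is represented by the complex
\begin{equation}\label{eq_var}
{\rm Var}\colon\phi_{f,1}M\longrightarrow\psi_{f,1}M(-1)
\end{equation}
in degrees $0$ and $1$. Both terms are graded pieces of the $V$-filtration on the push-forward of $M$ by the graph of $f$, with the induced Hodge filtration. This gives the inequality.
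\end{proof}

\subsection{The minimal exponent}\label{sec_min_exp}
Let $Z$ be a local complete intersection subscheme of pure codimension $r$ in a smooth variety $X$. We have $\al(Z)=\min_{x\in Z}\al_x(Z)$, and the function $x\mapsto\al_x(Z)$ is lower semicontinuous. We need the following further properties.

\begin{enumerate}
\item[(M1)] If $Z$ is defined by one function $f$, then $-\al_x(Z)$ is the largest root of $b_{f,x}(s)/(s+1)$, where $b_{f,x}$ is the local Bernstein-Sato polynomial, a divisor of $b_f$. (If there is no root, then $Z$ is smooth at $x$ and $\al_x(Z)=\infty$.) For an integer $p\geq 0$ and a rational $\beta\in(0,1]$, we have $\al_x(f)\geq p+\beta$ if and only if $\partial_t^p\delta_f\in V^{\beta}B_f$ near $x$; see \cite[Section~6]{MP1}.

\item[(M2)] If $Z$ is defined by $f_1,\ldots,f_r$ and $G=\sum_i\lambda_if_i$ on $X\times\A^r$, then
$$\al_x(Z)=\min_{\lambda\neq 0}\al_{(x,\lambda)}(G).$$
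This is \cite[Theorem~1.1]{CDMO}, applied to small neighborhoods of $x$, together with the homogeneity of $G$ in $\lambda$.

\item[(M3)] If $H$ is a smooth subvariety through $x$ and $Z\cap H$ has codimension $r$ in $H$, then $\al_x(Z\cap H)\leq\al_x(Z)$. Moreover, the minimal exponent is lower semicontinuous along a section of a flat family; see \cite[Theorem~1.2]{CDMO} and \cite[Theorem~E]{MP1}.

\item[(M4)] A form of degree $a\geq 2$ in $N$ variables with an isolated singularity has minimal exponent $N/a$.

\item[(M5)] We have $\min\{\al(Z),r\}=\lct(X,Z)$. If this number is $r$, then $Z$ is reduced; see \cite[Section~2.3]{CDM}.
\end{enumerate}

\subsection{$k$-Du Bois and $k$-rational singularities}
We use these notions only for local complete intersections, and only through the next three results. For the definitions, see \cite[Section~2]{CDM}. We denote by $E_p\cH^r_Z(\cO_X)$ the subsheaf annihilated by the $(p+1)$-st power of the ideal of $Z$.

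\begin{thm}[{\cite[Theorem~F]{MP2}, \cite[Theorem~1.3]{CDMO}, \cite[Theorem~1.1]{CDM}}]\label{thm_numerical}
Let $Z$ be a reduced local complete intersection of pure codimension $r$ in a smooth variety $X$. The following are equivalent: $Z$ is $k$-Du Bois; $\al(Z)\geq k+r$; and $F_p\cH^r_Z(\cO_X)=E_p\cH^r_Z(\cO_X)$ for all $p\leq k$. Moreover, $Z$ is $k$-rational if and only if $\al(Z)>k+r$.
\end{thm}

In particular, for $k\geq 1$ a $k$-Du Bois local complete intersection is $(k-1)$-rational, hence normal.

If $Z$ is a local complete intersection variety of pure dimension $q$, then both
$$\Q_Z^H[q]\quad\text{and}\quad\bD_Z:=\bD\big(\Q_Z^H[q]\big)(-q)$$
are mixed Hodge modules. The intersection complex ${\rm IC}_Z\Q^H$ is a quotient of the first and a subobject of the second.

\begin{thm}[{\cite[Theorem~3.1]{CDM}}]\label{thm_IC}
If $Z$ is a $k$-rational local complete intersection of pure dimension $q$, then the kernel of $\Q_Z^H[q]\to{\rm IC}_Z\Q^H$ and the cokernel of ${\rm IC}_Z\Q^H\to\bD_Z$ satisfy $h\leq q-k-1$.
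\end{thm}

Indeed, in an ambient variety of dimension $q+r$, the cited theorem says that both morphisms are isomorphisms on $F_{p+r}$ for $p\leq k$. It follows that every simple subquotient of $\Q_Z^H[q]$ or $\bD_Z$ whose support is nowhere dense in $Z$ satisfies $h\leq q-k-1$.

\begin{thm}[{\cite[Theorem~1.2]{Ch}}]\label{thm_Chen}
Let $Z$ be a local complete intersection variety and $D$ an effective Cartier divisor on $Z$. If $D$ is $k$-Du Bois and $Z\smallsetminus D$ is $k$-rational, then $Z$ is $k$-rational.
\end{thm}

\section{Pull-back by morphisms with $k$-Du Bois fibers}\label{sec_pullback}

Throughout this section, $g\colon X\to Y$ is a flat morphism of smooth, irreducible varieties of dimensions $n$ and $e$, and $\Sigma\subseteq X$ is the locus where $g$ is not smooth. If $f=P\circ g$, we identify $g^*B_P$ with $B_f$ by sending $1\otimes\partial_t^j\delta_P$ to $\partial_t^j\delta_f$. This is compatible with $t$, $\partial_t$, and $F_{\bullet}$. By flatness, $g^*(F_pV^{\beta}B_P)$ is a subsheaf of $F_pB_f$. It agrees with $F_pV^{\beta}B_f$ on $X\smallsetminus\Sigma$, where $g$ is \'etale locally a projection.

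We first record what follows from condition (b) in Theorem~\ref{thm_pullback}.

\begin{lem}\label{lem_consequences}
Suppose that $g$ satisfies condition {\rm (b)} in Theorem~\ref{thm_pullback}.
\begin{enumerate}
\item[(i)] If $D$ is a reduced divisor on $Y$, then $g^*D$ is reduced, and $I_p(\alpha g^*D)=I_p(\alpha D)\cdot\cO_X$ for all $p\leq k$ and $\alpha\in\Q_{>0}$.
\item[(ii)] If $W\subseteq Y$ is closed, then $F_p\cH^q_{g^{-1}(W)}(\cO_X)=g^*F_p\cH^q_W(\cO_Y)$ for all $p\leq k$ and all $q$.
\item[(iii)] If $W$ is a local complete intersection in $Y$ and $x\in g^{-1}(W)$, then
$$\min\big\{\al_x(g^{-1}(W)),k+1\big\}=\min\big\{\al_{g(x)}(W),k+1\big\}.$$
\item[(iv)] If $P\in\cO_Y(Y)$ is nonzero and $C$ is a positive integer with $C\cdot\deg(b_P)\leq k$, then
$$b_{P\circ g}^{\leq C}(s)\quad\text{divides}\quad\prod_{j=0}^{C-1}b_P(s+j).$$
\end{enumerate}
\end{lem}

\begin{proof}
We begin with (iii). If $W$ is defined by one function $P$, then (b) and the faithful flatness of $\cO_{Y,g(x)}\to\cO_{X,x}$ show that, for $p\leq k$, we have $\partial_t^p\delta_{P\circ g}\in V^{\beta}$ at $x$ if and only if $\partial_t^p\delta_P\in V^{\beta}$ at $g(x)$. The assertion then follows from (M1). We postpone the case of higher codimension to the end of this section. It is not used before then.

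For (i), the hypersurface case of (iii) and (M5) show that $g^*D$ is reduced over the smooth locus of $D$. By flatness, the inverse image of $D_{\rm sing}$ has codimension at least $2$, so $g^*D$ is reduced. The formula for the Hodge ideals follows from (b) and (\ref{eq_Hodge_ideal}).

For (ii), we may assume that $W\neq Y$ and that $W$ is defined by nonzero functions $P_1,\ldots,P_r$. The local cohomology is computed by the \v{C}ech complex, whose terms are sums of modules $\cO_Y[1/P_I]$, with $P_I=\prod_{i\in I}P_i$. This is a complex of mixed Hodge modules. By strictness, $F_p\cH^q_W(\cO_Y)$ is the $q$-th cohomology of its subcomplex $F_p$. The same holds on $X$. Applying (i) to the reduced divisors of the $P_I$, we see that for $p\leq k$ the subcomplex on $X$ is the pull-back of the one on $Y$. We conclude by flatness.

For (iv), let $f=P\circ g$ and $B(s)=\prod_{j=0}^{C-1}b_P(s+j)$. Iterating the functional equation of $P$ gives
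$$B(s)\delta_P\in\cD_Y[s]\cdot t^C\delta_P\subseteq V^{>C}B_P.$$
We also have $B(s)\delta_P\in F_kB_P$, because $\deg(B)\leq k$. Condition (b) thus gives $u:=B(s)\delta_f\in V^{>C}B_f$. By (\ref{eq_Sabbah}), all roots of $b_u$ are $<-C$. Finally,
$$b_u(s)B(s)\delta_f\in\cD_X\langle s,t\rangle\cdot tB(s)\delta_f\subseteq\cD_X\langle s,t\rangle\cdot t\delta_f.$$
Therefore $b_f$ divides $b_uB$, and so $b_f^{\leq C}$ divides $B$.
\end{proof}

\begin{rmk}
The proof of (iv) bounds a Hodge level by the degree of a product of shifted Bernstein-Sato polynomials. Related estimates, for a fixed function, are studied by L\H{o}rincz and Yang in \cite{LY}.
\end{rmk}

The following is the main technical point of the paper.

\begin{prop}\label{prop_key}
Suppose that the fibers of $g$ are reduced and $k$-Du Bois, with $k\geq 1$.
\begin{enumerate}
\item[(i)] For every quasi-coherent sheaf $\cG$ on $Y$ and every closed subset $\Sigma_0\subseteq\Sigma$, we have $\cH^0_{\Sigma_0}(g^*\cG)=\cH^1_{\Sigma_0}(g^*\cG)=0$.
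\item[(ii)] If $P\in\cO_Y(Y)$ is nonzero, $f=P\circ g$, and $\gamma\in(0,1]\cap\Q$, then $F_k\gr_V^{\gamma}B_f$ has no nonzero local section supported on $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
The fibers of $g$ are normal, so $\Sigma$ has codimension at least $2$ in each of them. By constructibility, the same holds in the fibers over non-closed points. All these fibers are Cohen-Macaulay. Hence for $\cG$ coherent and for every scheme point $x\in\Sigma$, with image $y$, we have
$$\depth(g^*\cG)_x=\depth\cG_y+\depth\cO_{X_y,x}\geq 2.$$
This proves (i) for coherent sheaves, and the general case follows by taking direct limits. We prove (ii) in four steps.

\medskip

\noindent{\bf Step 1. Base change}. Choose $m\geq 1$ such that $m\gamma\in\Z$. Let $U=\{P\neq 0\}\subseteq Y$, and let $U'\to U$ be the finite \'etale cover given by $z^m=P$. By resolving $\{z^m=P\}\subseteq Y\times\A^1$, we obtain a projective morphism $\pi\colon Y'\to Y$ with $Y'$ smooth of pure dimension $e$, such that $\pi^{-1}(U)=U'$ and $Y'\smallsetminus U'=D_1\cup\ldots\cup D_b$ is a simple normal crossing divisor. Let $X'=X\times_YY'$, with projections
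$$g'\colon X'\to Y'\quad\text{and}\quad\pi'\colon X'\to X.$$
For $I\subseteq\{1,\ldots,b\}$, put $D_I=\bigcap_{i\in I}D_i$ and $X_I=g'^{-1}(D_I)$, so that $X_{\emptyset}=X'$. We ignore the $X_I$ that are empty. The morphism $g'$ is smooth outside $\Sigma'=\pi'^{-1}(\Sigma)$, and $\Sigma'\cap X_I$ is nowhere dense in $X_I$ for all $I$.

By flatness, $X_I$ is a local complete intersection of codimension $e$ in the smooth variety $X\times D_I$, so it has pure dimension $n-|I|$. Its intersection with each $X\times\{y'\}$ is a fiber of $g$. By (M3) and Theorem~\ref{thm_numerical}, we have $\al(X_I)\geq k+e$. Thus every $X_I$ is reduced and $k$-Du Bois, hence $(k-1)$-rational.

For $X'$ itself, more is true. The open subset $O=g'^{-1}(U')$ is \'etale over $X$, hence smooth. Its complement is the union of the $k$-Du Bois Cartier divisors $X_{\{i\}}$. We apply Theorem~\ref{thm_Chen} to the open subsets $X'\smallsetminus\bigcup_{i>j}X_{\{i\}}$, successively for $j=1,\ldots,b$, and find that $X'$ is $k$-rational.

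We now apply Theorem~\ref{thm_IC}, with index $k$ for $X'$ and with index $k-1$ for the other $X_I$. Since $n-|I|-k\leq n-k-1$ when $I\neq\emptyset$, we conclude that
\begin{equation}\label{eq_small}
h(A)\leq n-k-1
\end{equation}
for every simple subquotient $A$ of some $\Q^H_{X_I}[n-|I|]$ or $\bD_{X_I}$ that is supported on $\Sigma'$.

\medskip

\noindent{\bf Step 2. Comparison of the two pull-backs}. Let $j'\colon U'\hookrightarrow Y'$ and $j_O\colon O\hookrightarrow X'$ be the inclusions, and put $N=j'_!\Q^H_{U'}[e]$. This is a mixed Hodge module, and it is an iterated extension of the modules $\Q^H_{D_I}[e-|I|]$. With $c=n-e$, we define
$$K_0=g'^*N[c]=j_{O!}\Q_O^H[n]\quad\text{and}\quad K=g'^!N(-c)[-c].$$
These two functors take $\Q^H_{D_I}[e-|I|]$ to $\Q^H_{X_I}[n-|I|]$ and to $\bD_{X_I}$, respectively. Therefore $K_0$ and $K$ are mixed Hodge modules, and all their simple subquotients supported on $\Sigma'$ satisfy (\ref{eq_small}).

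Since $O$ and $U'$ are smooth, we have $K|_O\simeq\Q_O^H[n]$. Adjunction gives a morphism
$$\theta\colon K_0\simeq j_{O!}(K|_O)\longrightarrow K.$$
Outside $\Sigma'$ the morphism $g'$ is smooth, so there $K$ is isomorphic to $K_0$. In particular, there $K$ is the $!$-extension of its restriction to $O$, and so $\theta$ is an isomorphism outside $\Sigma'$. The kernel and the cokernel of $\theta$ are thus supported on $\Sigma'$. By Lemma~\ref{lem_h}(i), the cone $Q$ of $\theta$ satisfies
\begin{equation}\label{eq_cone}
h(Q)\leq n-k-1.
\end{equation}

\medskip

\noindent{\bf Step 3. A bound for local cohomology}. Let $M=\pi'_*K_0$. This is the $!$-extension to $X$ of the direct image of $\Q_O^H[n]$ by the finite \'etale cover $O\to\{f\neq 0\}$. Since $\{f\neq 0\}\hookrightarrow X$ is affine, $M$ is a mixed Hodge module. For the same reason, $\pi_*N$ is a mixed Hodge module on $Y$. Let $\cG$ be its underlying $\cD_Y$-module. Base change \cite[(4.4.3)]{Sa2} gives
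$$\pi'_*K\simeq g^!(\pi_*N)(-c)[-c].$$
As $g$ is flat, the right-hand side is a mixed Hodge module with underlying $\cD_X$-module $g^*\cG$.

Put $\Sigma_0=\Sigma\cap\{f=0\}$. By (i), we have $\cH^i_{\Sigma_0}(\pi'_*K)=0$ for $i\leq 1$. The exact triangle
$$M\longrightarrow\pi'_*K\longrightarrow\pi'_*Q\overset{+1}{\longrightarrow}$$
then gives $\cH^1_{\Sigma_0}(M)\simeq\cH^0_{\Sigma_0}(\pi'_*Q)$. From (\ref{eq_cone}) and Lemma~\ref{lem_h}(iii),(iv), we deduce that
\begin{equation}\label{eq_H1}
h\big(\cH^1_{\Sigma_0}(M)\big)\leq n-k-1.
\end{equation}

\medskip

\noindent{\bf Step 4. Passing to nearby cycles}. Let $\Psi=\psi_{f,1}M$. We first recall its description. On $\{f\neq 0\}$, the $\cD$-module underlying $M$ is the sum of the $\cO\cdot f^a$, for $a\in\{0,\frac{1}{m},\ldots,\frac{m-1}{m}\}$, and its Hodge filtration jumps only at $0$. The substitution $s\mapsto s+a$ identifies $V^{\beta-a}$ of $\cO_X[1/f,s]f^s$ with $V^{\beta}$ of $\cO_X[1/f,s]f^{s+a}$. The terms $V^{\beta}$ with $\beta>0$, and the Hodge filtration on them, are determined by the restriction to $\{f\neq 0\}$; see \cite[Section~3.2]{Sa1}. On this open set, the Hodge filtration is given by the degree in $s$, which the substitution preserves. Hence the $\cD_X$-module underlying $\Psi$ is
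$$\bigoplus_{\beta\in\frac{1}{m}\Z\cap(0,1]}\gr_V^{\beta}B_f,$$
and $F_{p+1}\Psi$ is the sum of the $F_p\gr_V^{\beta}B_f$.

Let $T=\cH^0_{\Sigma_0}(\Psi)$. Since $\Psi$ is supported on $\{f=0\}$, this subobject consists of all sections of $\Psi$ supported on $\Sigma$, and it carries the induced Hodge filtration. If (ii) fails, then $F_{k+1}T\neq 0$, that is,
\begin{equation}\label{eq_contra}
h(T)\geq n-k-1.
\end{equation}

Let $i$ be the inclusion of $\{f=0\}$ in $X$. We have $i^*M=0$, so the morphism ${\rm can}\colon\psi_{f,1}M\to\phi_{f,1}M$ is an isomorphism. Therefore (\ref{eq_var}) gives an exact triangle
$$i_*i^!M\longrightarrow\Psi\longrightarrow\Psi(-1)\overset{+1}{\longrightarrow}.$$
Taking local cohomology along $\Sigma_0\subseteq\{f=0\}$, we obtain an exact sequence
$$T\longrightarrow T(-1)\longrightarrow\cH^1_{\Sigma_0}(M).$$
By Lemma~\ref{lem_h}(i),(ii) and (\ref{eq_H1}), we have $h(T)+1\leq\max\{h(T),n-k-1\}$. This contradicts (\ref{eq_contra}), and the proposition is proved.
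\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_pullback}]
Suppose first that (a) holds. After shrinking $Y$, we may assume that $P\in\cO_Y(Y)$. Let $f=P\circ g$ and $p\leq k$, and consider the subsheaves
$$A_1=F_pV^{\beta}B_f\quad\text{and}\quad A_2=g^*(F_pV^{\beta}B_P)$$
of $F_pB_f$. The quotient $F_pB_f/A_2$ is pulled back from $Y$, so by Proposition~\ref{prop_key}(i) it has no nonzero local section supported on $\Sigma$. Since $F_pB_f\subseteq V^{>-p}B_f$, the quotient $F_pB_f/A_1$ has a finite filtration with graded pieces of the form $F_p\gr_V^{\beta'}B_f$. By Lemma~\ref{lem_shift} and Proposition~\ref{prop_key}(ii), it has no such section either. As $A_1$ and $A_2$ agree outside $\Sigma$, both $(A_1+A_2)/A_1$ and $(A_1+A_2)/A_2$ vanish. This proves (b).

Conversely, suppose that (b) holds, and let $y\in g(X)$. After shrinking $Y$, we have algebraic coordinates $y_1,\ldots,y_e$ whose only common zero is $y$. The function $P=y_1\cdots y_e$ has log canonical threshold $1$. By the hypersurface case of Lemma~\ref{lem_consequences}(iii), so does $P\circ g$. This function lies in the $e$-th power of the ideal of the fiber $X_y$. Hence $\lct(X,X_y)=e$, and $X_y$ is reduced by (M5). For $p\leq k$, Lemma~\ref{lem_consequences}(ii) and flatness give
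$$F_p\cH^e_{X_y}(\cO_X)=g^*F_p\cH^e_{\{y\}}(\cO_Y)=g^*E_p\cH^e_{\{y\}}(\cO_Y)=E_p\cH^e_{X_y}(\cO_X).$$
Thus $X_y$ is $k$-Du Bois by Theorem~\ref{thm_numerical}.
\end{proof}

\begin{proof}[End of the proof of Lemma~\ref{lem_consequences}(iii)]
Suppose that $W$ is defined near $g(x)$ by a regular sequence $P_1,\ldots,P_r$. By Theorem~\ref{thm_pullback}, the fibers of $g$ are $k$-Du Bois. The same then holds for $g\times{\rm id}_{\A^r}$, which therefore also satisfies (b). We apply the hypersurface case to this morphism and to the function $\sum_i\lambda_iP_i$, and conclude by (M2).
\end{proof}

\section{Small subalgebras with $k$-Du Bois fibers}\label{sec_small}

In this section we fix $d\geq 2$ and put $R=\C[x_1,\ldots,x_n]$. For $q\in R$, let $\Crit(q)\subseteq\A^n$ be the common zero locus of the partial derivatives of $q$. By convention, the empty set has infinite codimension.

Let $g_1,\ldots,g_e\in R$ be forms with degrees between $1$ and $d$. We say that this sequence has \emph{rank at least $N$} if, whenever $q$ is a nontrivial linear combination of members of one and the same degree, we have $q\neq 0$ and $\codim\Crit(q)\geq N$.

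We use the following theorem of Schmidt \cite{Sch}, in the form given in \cite[Theorem~A]{AH}. There is an integer $A(d,N)$, independent of $n$, such that every form $q$ with $2\leq\deg(q)\leq d$ and $\codim\Crit(q)<N$ is a sum of at most $A(d,N)$ products of two forms of positive degree. The next lemma is the standard regularization procedure from these papers. We recall the argument, since we need the rank to be large as a function of $e$.

\begin{lem}\label{lem_regularization}
For every $r$ and every function $\Phi\colon\Z_{\geq 0}\to\Z_{>0}$, there is an integer $E=E(d,r,\Phi)$ with the following property. Given $f_1,\ldots,f_r\in R$ of degree at most $d$, there is a sequence of forms $g_1,\ldots,g_e$ of rank at least $\Phi(e)$, with $e\leq E$, such that
$$f_i=P_i(g_1,\ldots,g_e),\quad\text{with}\quad\deg(P_i)\leq d\quad\text{for all}\ i.$$
\end{lem}

\begin{proof}
We start with the sequence of all nonzero homogeneous components of positive degree of the $f_i$. Suppose that the current sequence has length $e$ and does not have rank at least $\Phi(e)$. Choose a combination $q$ that violates the condition, and a member $g_j$ that occurs in $q$ with nonzero coefficient. If $q=0$, we delete $g_j$. Otherwise $\deg(q)\geq 2$, and we can write $q=\sum_iu_iv_i$, with at most $A(d,\Phi(e))$ terms and with $u_i$ and $v_i$ of smaller degree. We then replace $g_j$ by the $u_i$ and $v_i$. In both cases, the algebra generated by the sequence still contains the $f_i$.

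Let $e_a$ be the number of members of degree $a$. Each step decreases $(e_d,\ldots,e_1)$ lexicographically. There are finitely many possible initial vectors, and each vector has finitely many possible successors, independently of $n$. By K\H{o}nig's lemma, only finitely many vectors can occur, which gives the bound $E$. Finally, we may take each $P_i$ to have weighted degree at most $d$ for the weights $\deg(g_j)\geq 1$, and then $\deg(P_i)\leq d$.
\end{proof}

Kazhdan and Ziegler \cite{KZ} showed that maps of high rank have fibers with rational singularities. We need the higher version of this fact. The estimate for a single polynomial in the proof below is the standard one based on \cite{MP1}; compare \cite{CN}.

\begin{prop}\label{prop_high_rank}
Let $k\geq 1$. If $g_1,\ldots,g_e$ has rank at least $N=d(k+e)$, then $g=(g_1,\ldots,g_e)\colon\A^n\to\A^e$ is faithfully flat, and its fibers are reduced and $k$-Du Bois.
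\end{prop}

\begin{proof}
For $0\neq\lambda\in\C^e$, the top-degree part $q_{\lambda}$ of $\sum_j\lambda_jg_j$ is a nontrivial combination of members of one degree. If it is linear, then $\sum_j\lambda_jg_j$ has no critical points. Otherwise, the points at infinity of the critical locus of $\sum_j\lambda_jg_j$ lie in the projectivization of $\Crit(q_{\lambda})$. In either case, this critical locus has codimension at least $N$. The non-smooth locus of $g$ is the union of these sets over $[\lambda]\in{\mathbf P}^{e-1}$, so its codimension is at least $N-e+1>e$.

Every component of a fiber of $g$ has codimension at most $e$. It therefore meets the smooth locus of $g$, and so has codimension exactly $e$. Thus $g$ is flat. Its image is open, contains $0$, and is stable under a $\C^*$-action with positive weights. Hence $g$ is surjective.

Let $x\in\A^n$ and $Z=g^{-1}(g(x))$. By (M5) and Theorem~\ref{thm_numerical}, it remains to show that $\al_x(Z)\geq N/d$. By (M2) and (M3), it is enough to show, for each $\lambda\neq 0$, that
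$$\al_x(q)\geq N/d,\quad\text{where}\quad q=\sum_j\lambda_j\big(g_j-g_j(x)\big).$$
This is clear if $a=\deg(q)$ equals $1$. If $a\geq 2$, then by Bertini's theorem there is a linear subspace $L$ of dimension $N$ on which $q_{\lambda}$ has an isolated singularity. Consider the polynomials
$$q^{(\tau)}(z)=\tau^aq(x+z/\tau),\qquad z\in L.$$
They form a family over $\tau\in\A^1$, they all vanish at $z=0$, and $q^{(0)}=q_{\lambda}|_L$. For $\tau\neq 0$, the hypersurface germ defined by $q^{(\tau)}$ at $0$ is isomorphic to the one defined by $q|_{x+L}$ at $x$. Using (M3) and (M4), we obtain
$$\al_x(q)\geq\al_x(q|_{x+L})\geq\al_0(q_{\lambda}|_L)=N/a\geq N/d.\qedhere$$
\end{proof}

For Theorem~\ref{thm_sections}, we also need to know that high rank survives restriction to a subspace.

\begin{lem}\label{lem_restriction}
Suppose that $g_1,\ldots,g_e$ has rank at least $N$, where $e<N\leq\ell\leq n$. If $L\subseteq\A^n$ is a general linear subspace of dimension $\ell$, then $g_1|_L,\ldots,g_e|_L$ has rank at least $N-e$.
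\end{lem}

\begin{proof}
The linear members remain independent, since $\ell>e$. Fix a degree $a\geq 2$. The combinations $[q]$ of members of degree $a$ form a projective space of dimension at most $e-1$. Let $\mathbf G$ be the Grassmannian of $\ell$-dimensional subspaces, and consider the set of triples $(z,[q],L)$ with $0\neq z\in L$ and $dq_z|_L=0$.

The condition $z\in L$ has codimension $n-\ell$ in $\mathbf G$. Hence the triples with $dq_z=0$ form a set of dimension at most $\dim\mathbf G+\ell-N+e-1$. If $dq_z\neq 0$, then the condition $L\subseteq\ker(dq_z)$ has codimension at least $\ell-1$ among the subspaces containing $z$. Hence the remaining triples form a set of dimension at most $\dim\mathbf G+e$. It follows that, for general $L$ and for all $q$,
$$\dim\Crit(q|_L)\leq\max\{\ell-N+e-1,\,e\}\leq\ell-(N-e).$$
In particular $q|_L\neq 0$, and the lemma follows.
\end{proof}

\section{Uniformity results in bounded degree}\label{sec_uniform}

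We now combine the last two sections. In all the proofs we may and will assume that $d\geq 2$.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
For each $e$, let $\mathcal B_e$ be the set of Bernstein-Sato polynomials of nonzero polynomials of degree at most $d$ in $e$ variables. This set is finite by \cite{Ly}. Choose $k(e)\geq 1$ such that $k(e)\geq C\cdot\deg(b)$ for all $b\in\mathcal B_e$, and put
$$\Phi(e)=d\big(k(e)+e\big),\qquad E=E(d,1,\Phi).$$

Let $f$ be nonconstant, of degree at most $d$. By Lemma~\ref{lem_regularization}, we can write $f=P\circ g$, where $\deg(P)\leq d$ and $g=(g_1,\ldots,g_e)$ has rank at least $\Phi(e)$, with $e\leq E$. By Proposition~\ref{prop_high_rank}, the morphism $g$ is flat, with $k(e)$-Du Bois fibers. Theorem~\ref{thm_pullback} and Lemma~\ref{lem_consequences}(iv) now show that $b_f^{\leq C}(s)$ divides $\prod_{j=0}^{C-1}b_P(s+j)$. Since $b_P$ lies in the finite set $\bigcup_{e\leq E}\mathcal B_e$, there are only finitely many possibilities for $b_f^{\leq C}(s)$.
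\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
If $\fa=(f_1,\ldots,f_r)$, then $b_{\fa}(s)=b_G(s)/(s+1)$, where $G=\sum_i\lambda_if_i$, by \cite[Theorem~1.1]{Mu}. We have $\deg(G)\leq d+1$ whatever $r$ is, so (i) follows from Theorem~\ref{thm_main}.

In (ii), suppose that $Z$ has codimension $r$ at $x$. By Nakayama's lemma, it is defined near $x$ by $r$ of the given equations. Let $G$ be formed from these. By (M1) and (M2), if $\al_x(Z)$ is finite, then $-\al_x(Z)$ is a root of $b_G(s)$. We conclude again by Theorem~\ref{thm_main}.

In (iii), the meromorphic continuation of $|f|^s$ is obtained from the functional equation. Every pole is therefore of the form $\rho-j$, where $\rho<0$ is a root of $b_f(s)$ and $j\in\Z_{\geq 0}$. If $\rho-j\geq-C$, then $\rho\geq-C$ and $j<C$, which leaves finitely many possibilities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_Stillman}]
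Apply Lemma~\ref{lem_regularization} with $\Phi(e)=d(k+e)$, and let $S=\C[g_1,\ldots,g_e]$. By Proposition~\ref{prop_high_rank}, this is a polynomial ring in $e\leq E$ variables, $R$ is faithfully flat over $S$, and the fibers are $k$-Du Bois. Assertions (i) and (ii) follow from Theorem~\ref{thm_pullback} and Lemma~\ref{lem_consequences}(i),(ii). Each of the $R$-modules in the statement is thus obtained by extension of scalars from a finitely generated $S$-module. Such a module has a projective resolution of length at most $e$, and this remains a resolution after tensoring with $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_sections}]
Put $\Phi(e)=d(C+e)+e$, $E=E(d,r,\Phi)$, and $\ell=\Phi(E)$. Given $x\in Z$, we may assume after a translation that $x=0$. Choose $r$ of the equations, $f_1,\ldots,f_r$, that define $Z$ near $0$, and write $f_i=P_i\circ g$ as in Lemma~\ref{lem_regularization}. By Lemma~\ref{lem_restriction} and Proposition~\ref{prop_high_rank}, both $g$ and $g|_L$ are flat, with $C$-Du Bois fibers.

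Let $W\subseteq\A^e$ be defined by $P_1,\ldots,P_r$. By flatness, $W$ is a complete intersection of codimension $r$ near $0$. Near $0$ we also have $Z=g^{-1}(W)$ and $Z\cap L=(g|_L)^{-1}(W)$. Theorem~\ref{thm_pullback} and Lemma~\ref{lem_consequences}(iii), applied to $g$ and to $g|_L$, show that both sides of the equality in (i) are equal to $\min\{\al_0(W),C\}$.

The same lemma shows that, near $0$, the set in (ii) is the inverse image under $g$ of $\{y\in W\mid\al_y(W)\leq c\}$. Since $g$ is flat, every component of this inverse image has codimension at most $e\leq\ell$. As $x$ was arbitrary, this proves (ii).
\end{proof}

\end{document}
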